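\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}} \def\bR{\mathbb{R}} \def\bT{\mathbb{T}} \def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}} \def\cB{\mathcal{B}} \def\cD{\mathcal{D}} \def\cG{\mathcal{G}}
\def\cH{\mathcal{H}} \def\cI{\mathcal{I}} \def\cJ{\mathcal{J}} \def\cM{\mathcal{M}}
\def\cN{\mathcal{N}} \def\cR{\mathcal{R}} \def\cT{\mathcal{T}}
\def\la{\langle} \def\ra{\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\eee}{\mathrm e}
\newcommand{\ud}{\mathrm{\,d}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
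\newcommand{\eps}{\varepsilon}
\newcommand{\dirac}{\boldsymbol\delta}

\title[Exponential growth of Sobolev norms on $\bT^4$]{Infinite time bubbling and exponential growth of Sobolev norms for the energy-critical NLS on $\bT^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the focusing cubic Schr\"odinger equation on the four-dimensional torus which are global forward in time, are bounded in $H^1$, and whose $H^s$ norms grow exponentially for every $s>1$. They approach the sum of a small standing wave and two ground states of opposite signs, concentrating at the rate $t^\beta\eee^{-\kappa t}$. Four is the lowest dimension in which the cubic equation on a torus can behave in this way.

The concentration is driven by the stable mode of a standing wave which vanishes at the two concentration points. The main difficulty is that the ground state is not in $L^2$. In the stability analysis we deal with it by the modified modulation parameters of Jendrej, Li and Xu. In the construction of the approximate solution it produces a nonlocal equation for the scale and the phase, which we solve with the help of a lattice point count.
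\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Let $\bT^4=(\bR/2\pi\bZ)^4$. We study the focusing cubic Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u):=|u|^2u,\qquad x\in\bT^4 .
\end{equation}
Its flow preserves the mass $\|u\|_{L^2}^2$ and the energy $\int(\frac12|\nabla u|^2-\frac14|u|^4)\ud x$. On $\bR^4$ the equation is energy-critical, and it has the stationary solution
\[
W(y):=\big(1+|y|^2/8\big)^{-1},
\]
called the \emph{ground state}. For $z=\lambda\eee^{i\theta}$ with $\lambda>0$ and a function $\varphi$ on $\bR^4$ we put
\[
\varphi_z(x):=\frac{\eee^{i\theta}}{\lambda}\varphi\Big(\frac x\lambda\Big),\qquad\text{so that}\qquad W_z(x)=\frac{8z}{8|z|^2+|x|^2}.
\]
We refer to the functions $W_z$ as \emph{bubbles}.

Suppose that a global solution of a periodic nonlinear Schr\"odinger equation is bounded in $H^1$. Can its $H^s$ norms, $s>1$, be unbounded, and how fast can they grow? Bourgain \cite{Bo00} raised this question for the defocusing cubic equation, for which the $H^1$ bound is automatic. For the cubic equation on $\bT^N$ with $N\le3$ the growth is at most polynomial, see Bourgain \cite{Bo96}, Staffilani \cite{St97} and the account in \cite{DeGe}. These arguments use the sign of the nonlinearity only through the $H^1$ bound. They do rely on subcriticality, and they break down for $N=4$.

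In the opposite direction, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and Guardia and Kaloshin \cite{GuKa} obtained arbitrarily large finite growth on $\bT^2$. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} found unbounded orbits on $\bR\times\bT^2$. Recently, Chen \cite{Ch1} proved that for each $s>1$ the defocusing cubic equation on $\bT^2$ has an unbounded $H^s$ orbit. In \cite{Ch2}, Chen constructed a smooth global solution of the focusing equation on $\bT^2$ which concentrates at a logarithmic rate, and hence is not bounded in $H^1$. Exponential growth is known for the cubic half-wave equation on the circle in the range $\frac12<s<\frac32$, see \cite{Ch3}. To our knowledge, no $H^1$-bounded solution with faster than polynomial growth was known for a Schr\"odinger equation with a pure power nonlinearity on a compact manifold.

For \eqref{eq:nls} the question is related to that of \emph{type II blow-up}, that is, concentration of bubbles with bounded energy norm. Yue \cite{Yue} proved global well-posedness of \eqref{eq:nls} below thresholds determined by $W$. For the energy-critical equation on $\bR^3$, concentration of a bubble was obtained in infinite time by Ortoleva and Perelman \cite{OrPe}, and in finite time by Schmid \cite{Sc} and Kim \cite{Ki}. Two-bubble solutions on $\bR^N$ were constructed by Jendrej \cite{Je17} for $N\ge7$ and by Jendrej, Li and Xu \cite{JLX} for $N=6$. In bounded domains, bubbling in infinite time is known for the critical heat equation, see Cort\'azar, del Pino and Musso \cite{CPM}. We are not aware of such a result for the energy-critical Schr\"odinger equation on a compact domain, where radiation can neither escape nor dissipate.

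\subsection{Main results}
We show that both phenomena occur for \eqref{eq:nls}. Fix a smooth radial function $\chi:\bR^4\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $x_*:=(\pi,\pi,\pi,\pi)$ and define on $\bT^4$ the pair of bubbles
\[
B_z(x):=(\chi W_z)(x)-(\chi W_z)(x-x_*).
\]

\begin{mainthm}\label{thm:main}
For every sufficiently small $\eps>0$ there exist a standing wave $\eee^{i\omega t}Q(x)$ of \eqref{eq:nls} with $\|Q\|_{H^1}=O(\eps)$, constants
\[
\kappa=\tfrac{\sqrt{15}}4\eps^2+O(\eps^4),\qquad \beta\in\bR,\qquad z_*\in\bC\setminus\{0\},\qquad T_0\ge1,
\]
and a solution $u\in C^\infty([T_0,\infty)\times\bT^4)$ of \eqref{eq:nls} such that, with $\lambda_0(t):=t^\beta\eee^{-\kappa t}$,
\begin{equation}\label{eq:main1}
\lim_{t\to\infty}\big\|\eee^{-i\omega t}u(t)-Q-B_{z_*\lambda_0(t)}\big\|_{H^1}=0 .
\end{equation}
This solution is bounded in $H^1$, and for every real $s>1$ there is $C_s>0$ such that
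\begin{equation}\label{eq:main2}
C_s^{-1}\big(t^{-\beta}\eee^{\kappa t}\big)^{s-1}\le\|u(t)\|_{H^s}\le C_s\big(t^{-\beta}\eee^{\kappa t}\big)^{s-1}\qquad\text{for all }t\ge T_0 .
\end{equation}
\end{mainthm}

\begin{remark}
The same function solves the focusing cubic equation on $\bT^N$ for all $N\ge4$. Hence the polynomial upper bound for $H^1$-bounded solutions of this equation holds exactly when $N\le3$. For a positive integer $n$, the solution $nu(n^2t,nx)$ satisfies \eqref{eq:main2} with $n^2\kappa$ in place of $\kappa$, so arbitrarily large exponential rates occur.
\end{remark}

\begin{remark}
The mass of $u$ equals that of $Q$, so it is arbitrarily small. The kinetic energy $\|\nabla u(t)\|_{L^2}^2$ converges to $2\|\nabla W\|_{L^2}^2+\|\nabla Q\|_{L^2}^2$. All of it, except for the amount $O(\eps^2)$ carried by $Q$, moves to infinitely high frequencies.
\end{remark}

\begin{remark}
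The focusing sign is essential for our construction. We make no claim about the defocusing equation, or about the behavior of $u$ for $t<T_0$.
\end{remark}

\subsection{Outline of the proof}
A bubble $W_z$ placed on a smooth background $u^*$ obeys, to leading order, the law $4i|\log\lambda|z'=-u^*(t,0)$, see Appendix~\ref{sec:heur}. To obtain $z\to0$ in infinite time, we need a background whose value at the origin decays, although its mass is conserved. In Section~\ref{sec:var} we find a standing wave $Q$ which vanishes to second order at $0$ and $x_*$, and which has a stable mode $\eee^{-\kappa t}\psi$ with $\psi(0)\neq0$. This mode comes from a transverse instability of the type discovered by Zakharov and Rubenchik \cite{ZaRu}. We impose the antisymmetry $u(x+x_*)=-u(x)$ in order to exclude all other instabilities. This is why there are two bubbles.

In Section~\ref{sec:approx} we build an approximate solution whose error decays faster than any exponential. As in Krieger, Schlag and Tataru \cite{KST}, we alternate between an elliptic problem at the scale of the bubble and a linear evolution problem away from it. They are compatible if $z$ solves a nonlocal equation, similar to the one met by D\'avila, del Pino and Wei \cite{DPW} for the harmonic map flow. Compared with the main term, the nonlocal term gains a factor $1/t$, but it loses regularity in time. Jacobi's four square theorem shows that the loss is only logarithmic. We can therefore treat this term perturbatively at time frequencies up to $\eee^{\epsilon_1t}$ for a small $\epsilon_1$, and the higher frequencies are negligible.

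It remains to show that perturbations grow at most at a fixed exponential rate, whereas the natural rate near the bubble is $\lambda^{-2}$. For this we use, in Section~\ref{sec:mod}, the main idea of \cite{JLX}. Since $W\notin\dot H^{-1}$, coercivity of the energy requires localized orthogonality conditions. The resulting modulation parameters have derivatives containing a linear term of size $\lambda^{-2}$. One removes this term by passing to \emph{modified parameters}, obtained by adding integrals of the remainder against the kernel elements, cut off far from the bubble. A related correction appears in Gustafson, Nakanishi and Tsai \cite{GNT}. In dimension $4$ the correction is larger than the energy norm of the remainder by a factor of almost $\lambda^{-1}$. We compensate by weighting the parameters with the mass of the bubble.

In Section~\ref{sec:boot} we combine the modified parameters with a mixed energy-virial functional, a device due to Rapha\"el and Szeftel \cite{RaSz}. We conclude by backward integration and compactness, following Merle \cite{Me90}. One direction is handled by a topological argument, as in \cite{CMM,Je17}.

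\subsection{Notation}
A function on $\bR^4$ is called \emph{symmetric} if it is even in each variable and invariant under $x_3\leftrightarrow x_4$. A function $h$ on $\bT^4$ is called symmetric if in addition $h(x+x_*)=-h(x)$. This class is preserved by \eqref{eq:nls}, and all our unknowns belong to it. Symmetric functions on $\bT^4$ contain only Fourier modes $k$ with $|k|^2$ odd, so $\Delta$ is invertible on them. We identify a symmetric function $\varphi$ on $\bR^4$ supported in $\{|x|\le2\}$ with the function $\varphi(x)-\varphi(x-x_*)$ on $\bT^4$. For example, $B_z=\chi W_z$. Accordingly, we set
\[
\la v,w\ra:=\Re\int_{\bR^4}\bar vw\ud x\quad\text{on }\bR^4,\qquad \la v,w\ra:=\frac12\Re\int_{\bT^4}\bar vw\ud x\quad\text{on }\bT^4 .
\]
All function spaces are regarded as real vector spaces. We write $d(x)$ for the distance from $x\in\bT^4$ to $\{0,x_*\}$, and $\Lambda:=1+y\cdot\nabla$. Finally, $f'(u)g:=2|u|^2g+u^2\bar g$, so that
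\begin{equation}\label{eq:cubic}
f(u+g)=f(u)+f'(u)g+f'(g)u+f(g).
\end{equation}

\section{Variational estimates}\label{sec:var}
\subsection{Linearization near a standing wave}
Given $\omega\in\bR$ and a real function $Q$, let $L:=-\Delta+\omega-f'(Q)$ and $\cA:=-iL$. Thus $Lh=L^+\Re h+iL^-\Im h$, where
\[
L^+:=-\Delta+\omega-3Q^2,\qquad L^-:=-\Delta+\omega-Q^2 .
\]

\begin{lemma}\label{lem:Q}
For small $\eps>0$ there exist $\omega\in\bR$ and a smooth, real, symmetric solution $Q$ of $-\Delta Q+\omega Q=Q^3$, with $\|Q\|_{H^1}=O(\eps)$ and $|Q|\lesssim d^2$, which has the following properties.
\begin{enumerate}[(i)]
\item There are $\kappa=\frac{\sqrt{15}}4\eps^2+O(\eps^4)$ and a smooth symmetric $\psi$ with $\cA\psi=-\kappa\psi$ and $\psi(0)\ne0$.
\item There is a smooth symmetric $\psi^*$ such that $\Pi h:=\la\psi^*,h\ra\psi$ is a projection commuting with $\eee^{t\cA}$, and
\begin{equation}\label{eq:group}
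\|\eee^{-s\cA}(1-\Pi)h\|_{L^2}\le C_\eps(1+s)\|h\|_{L^2}\qquad\text{for $s\ge0$ and symmetric $h$.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} The symmetric functions in $L^2$ form an orthogonal sum $X_1\oplus X_2\oplus X_3$. Here $X_1$ and $X_2$ consist of the functions of $(x_1,x_2)$ which are respectively odd and even under $x_1\leftrightarrow x_2$, and $X_3$ consists of the functions with zero mean in $(x_3,x_4)$. On the real functions in $X_j$, the lowest eigenvalue of $-\Delta$ equals $1$ and is simple, with eigenfunction
\[
\phi_1=\cos x_1-\cos x_2,\qquad\phi_2=\cos x_1+\cos x_2,\qquad\phi_3=\cos x_3+\cos x_4 .
\]
The other eigenvalues are at least $3$. The mean value of $\phi_j^2$ is $1$, and that of $\phi_1^2\phi_j^2$ is $\frac94,\frac14,1$ for $j=1,2,3$.

We look for $Q=\eps(\phi_1+q)$ with real $q\in X_1\cap H^4$ orthogonal to $\phi_1$. The equation reads $(-\Delta+\omega)(\phi_1+q)=\eps^2(\phi_1+q)^3$. The implicit function theorem at $(q,\omega,\eps^2)=(0,-1,0)$ gives a solution with $q=O(\eps^2)$ and $\omega=-1+\frac94\eps^2+O(\eps^4)$. It is smooth by elliptic regularity. Oddness under $x_1\leftrightarrow x_2$ gives $Q(0)=0$, and evenness gives $\nabla Q(0)=0$. Hence $|Q|\lesssim d^2$.

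The operators $L^\pm$ preserve each $X_j$. By first order perturbation theory, their lowest eigenvalues are, up to $O(\eps^4)$,
\[
\begin{array}{c|ccc}
&X_1&X_2&X_3\\ \hline
L^+&-\frac92\eps^2&\frac32\eps^2&-\frac34\eps^2\\[2pt]
L^-&0&2\eps^2&\frac54\eps^2
\end{array}
\]
and all the others are at least $1$. The lowest eigenvalue of $L^-$ on $X_1$ is exactly $0$, because $L^-Q=0$.

\textbf{Step 2.} On $X_3$ we have $L^->0$. The infimum of $\la L^+v,v\ra/\la(L^-)^{-1}v,v\ra$ over real $v\in X_3\cap H^1$ is negative, and it is attained by compactness. Call it $-\kappa^2$, with $\kappa>0$. Let $\psi_1$ be a minimizer and $\psi_2:=-\kappa(L^-)^{-1}\psi_1$. Then
\begin{equation}\label{eq:psi}
L^+\psi_1=\kappa\psi_2,\qquad L^-\psi_2=-\kappa\psi_1,\qquad\la\psi_1,\psi_2\ra<0 .
\end{equation}
Thus $\psi:=\psi_1+i\psi_2$ is smooth, $\cA\psi=-\kappa\psi$ and $\cA\bar\psi=\kappa\bar\psi$.

Since $\cA$ is the sum of a skew-adjoint operator and of $h\mapsto iQ^2\bar h$, we have $\kappa=O(\eps^2)$. Hence $\|(\Delta+1)\psi\|_{H^2}\lesssim\eps^2\|\psi\|_{H^2}$. After multiplication by a real number, $\psi=c\phi_3+O(\eps^2)$ in $H^4$, with $|c|=1$. As $\phi_3(0)=2$, this gives $\psi(0)\neq0$. Projecting \eqref{eq:psi} on $\phi_3$ we find $\kappa^2=\frac34\cdot\frac54\,\eps^4+O(\eps^6)$.

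\textbf{Step 3.} Put $\psi^*:=i\bar\psi/\la i\bar\psi,\psi\ra$. The denominator is $2\la\psi_1,\psi_2\ra\neq0$, and $\cA^*\psi^*=-\kappa\psi^*$. We have $X_3=\bR\psi\oplus\bR\bar\psi\oplus X_3'$, where the invariant subspace $X_3'$ is defined by $\la\psi_2,\Re h\ra=\la\psi_1,\Im h\ra=0$.

The flow $\eee^{t\cA}$ preserves $\la Lh,h\ra$. This form is $H^1$-coercive on $X_2$. It is also coercive on $X_3'$: on $X_3$ the operator $L^+$ has one negative eigenvalue and no kernel, and $\Re h$ is $L^+$-orthogonal to the negative direction $\psi_1$. On $X_1$, both $L^+$ and $L^-$ are positive definite on the orthogonal complement of $Q$, and $\la Q,\Re h\ra$ is conserved. Hence the flow on $X_1$ is bounded in $H^1$ modulo $iQ$. The remaining coordinate satisfies $\ddt\la Q,\Im h\ra=-\la L^+Q,\Re h\ra$, so it grows at most linearly.

Therefore $\eee^{t\cA}$ has norm $O(1+|t|)$ in $H^1$ on $X_1\oplus X_2\oplus X_3'$. The same is true in $H^{-1}$, because $\cA-1:H^1\to H^{-1}$ is an isomorphism commuting with the flow. By interpolation it is true in $L^2$. Since $\eee^{-s\cA}\bar\psi=\eee^{-\kappa s}\bar\psi$, we obtain \eqref{eq:group}.
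\end{proof}

From now on $\eps$ is fixed, and constants may depend on it.

\subsection{Linearization near a ground state}
Let $H:=-\Delta-f'(W)$ act on symmetric functions on $\bR^4$. We use the following known facts. They are proved in Duyckaerts and Merle \cite[Sections 3, 5 and 7]{DM09} for radial functions. On spherical harmonics of degree at least $2$ the operator $H$ is coercive by Rey \cite{Rey}, and degree $1$ is excluded by symmetry.

The kernel of $H$ in $\dot H^1$ is spanned by $\Lambda W$ and $iW$. There exist $\nu>0$ and nonzero radial Schwartz functions $\alpha^\pm$ such that
\begin{equation}\label{eq:alpha}
H(i\alpha^\pm)=\pm\nu\alpha^\pm,\qquad\text{and consequently}\qquad\la\alpha^\pm,\Lambda W\ra=\la\alpha^\pm,iW\ra=0 .
\end{equation}
For large $C$, the quantity $\la Hh,h\ra+C\sum_\pm\la\alpha^\pm,h\ra^2$ controls the square of the $\dot H^1$ distance from $h$ to $\ker H$.

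Both $W$ and $\Lambda W$ are positive on the support of $\chi$. Thus $h\mapsto\int\chi h\in\bC$ is injective on $\ker H$, and we obtain
\begin{equation}\label{eq:coer}
\int_{\bR^4}\chi h\ud y=0\quad\Longrightarrow\quad\la Hh,h\ra\ge c\|\nabla h\|_{L^2}^2-C\sum_\pm\la\alpha^\pm,h\ra^2 .
\end{equation}
We also note that $\int W^3=-3\int W^2\Lambda W=32\pi^2$.

\section{The approximate solution}\label{sec:approx}
\subsection{Classes of functions}
We set
\[
D:=i\partial_t-\omega,\qquad\Psi(U):=DU+\Delta U+f(U),\qquad P:=D+\Delta+f'(Q)=i\partial_t-L .
\]
Then $\eee^{i\omega t}U$ solves \eqref{eq:nls} if and only if $\Psi(U)=0$. The constants $\beta$ and $z_*\ne0$ are specified in \eqref{eq:beta} below. Let $\lambda_0(t)=t^\beta\eee^{-\kappa t}$ and $\rho(t,x):=\lambda_0(t)+d(x)$.

The following definitions concern smooth functions defined for all large $t$. The bounds are required for all integers $j,k\ge0$ and all $\delta>0$, with constants depending on them.
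\begin{itemize}
\item $\eta(t)\in S^a$ if $|\partial_t^k\eta|\lesssim\lambda_0^{a-\delta}$. We write $S^aX$ for functions with values in a Banach space $X$ satisfying the same bounds, and $S^\infty:=\bigcap_aS^a$.
\item $h(t,x)\in S^{a,b}$ if $|\partial_t^k\nabla^jh|\lesssim\lambda_0^{a-\delta}\rho^{-b-j}$.
\item $h(t,x)\in\cB$ if $|\partial_t^k\nabla^jh|\lesssim\rho^{1-j}$. No loss is allowed here.
\item $z(t)=\lambda(t)\eee^{i\theta(t)}$ is \emph{admissible} if $z/\lambda_0\to z_*$ and all derivatives of $z/\lambda_0$ are bounded.
\end{itemize}
The indices $a,b$ add under multiplication. We have $S^{a+c,b+c}\subset S^{a,b}\subset S^{a,b+c}$ for $c\ge0$, and $S^{a+1,0}\subset S^{a,-1}\subset\cB$ for $a>0$. Note that $Q\in S^{0,-2}\cap\cB$.

If $z$ is admissible, then $\lambda\simeq\lambda_0$, and $\lambda'/\lambda$ and $\theta'$ are bounded with all their derivatives. From $|\nabla_z^l\nabla_x^jB_z|\lesssim\lambda^{1-l}\rho^{-2-j}$ we get $B_z\in S^{1,2}$, and $B_{z+\eta}-B_z\in S^{a,2}$ whenever $\eta\in S^a$ with $a>1$.

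The goal of this section is the following result.
\begin{proposition}\label{prop:approx}
There exist an admissible $z$ and a symmetric $w\in S^{1,0}\cap\cB$ such that $U:=Q+B_z+w$ satisfies $\|\Psi(U)(t)\|_{H^s}\le C_{s,M}\eee^{-Mt}$ for all $s$ and $M$.
\end{proposition}

For any $U$ of this form, \eqref{eq:cubic} gives, with $B=B_z$,
\begin{equation}\label{eq:expand}
\Psi(U)=P(B+w)+f(B)+f'(B)w+\cR,\qquad\cR:=f'(B+w)Q+f'(w)B+f(w)\in S^{2,2}.
\end{equation}

\subsection{The outer and the inner problem}
Define
\[
\cG F(t):=\int_0^\infty\eee^{-s\cA}(1-\Pi)\big(iF(t+s)\big)\ud s .
\]
For a real function $p(t)$, a direct computation gives
\begin{equation}\label{eq:PG}
P\cG F=F+i\la\psi^*,iF\ra\psi,\qquad P(p\psi)=i(p'+\kappa p)\psi .
\end{equation}

\begin{lemma}\label{lem:outer}
Let $a>0$.
\begin{enumerate}[(i)]
\item If $2\le q<\infty$, then $\cG$ maps $S^aL^q$ to $S^aW^{2,q}$.
\item If $F\in S^{a,2}$, then $\cG F\in S^{a,0}$. If moreover $a>1$, then $Ph=F$ has a solution $h\in S^{a,0}$.
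\item If $F\in S^{a,0}$, then $\cG F-\chi\cdot(\cG F)(t,0)\in S^{a,-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\cG F$. Since $\cG$ commutes with $\partial_t$, \eqref{eq:group} shows that $F\in S^aL^2$ implies $h\in S^aL^2$. By \eqref{eq:PG},
\begin{equation}\label{eq:ell}
\Delta h=F+i\la\psi^*,iF\ra\psi-Dh-f'(Q)h .
\end{equation}
Hence $h\in S^aH^2\subset S^aL^q$, and using \eqref{eq:ell} again we get (i).

If $F\in S^{a,2}$, then $F\in S^{a-2+4/q}L^q$ for $q>2$. We apply (i) and $W^{2,q}\subset L^\infty$, with $q$ arbitrarily close to $2$. This gives the bounds defining $S^{a,0}$ for $j=0$ and all $k$. Suppose that they hold up to order $j$ in $x$. By \eqref{eq:ell}, $\Delta h$ then satisfies the bounds of $S^{a,2}$ up to order $j$. Interior elliptic estimates for $\partial_t^kh$ on the ball of center $x$ and radius $\rho(t,x)/10$ give the bounds of order $j+1$. Thus $h\in S^{a,0}$. If $a>1$, we obtain a solution of $Ph=F$ by adding $p\psi$, where $p(t)=\int_0^\infty\eee^{\kappa s}\la\psi^*,iF(t+s)\ra\ud s\in S^a$.

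If $F\in S^{a,0}$, then $h\in S^aW^{2,8}\subset S^aC^1$. So $h-\chi h(t,0)$ satisfies the bounds of $S^{a,-1}$ for $j=0$. Its Laplacian is in $S^{a,0}$, and the same interior estimates prove (iii).
\end{proof}

For admissible $z$ and symmetric $F$ on $\bT^4$, we regard $\chi F$ as a function on $\bR^4$ and set
\begin{equation}\label{eq:cz}
c_z(F):=\frac{\eee^{i\theta}}{32\pi^2\lambda}\Big(-\la(\Lambda W)_z,\chi F\ra+i\la(iW)_z,\chi F\ra\Big).
\end{equation}
This is the unique $c\in\bC$ for which $\chi F-f'(W_z)c$ is orthogonal to $(\Lambda W)_z$ and $(iW)_z$. We have
\begin{equation}\label{eq:czbound}
|\partial_t^kc_z(F)|\lesssim\sum_{l\le k}\int\rho^{-2}|\partial_t^lF|\ud x,\qquad\text{and}\qquad\int\rho^{-n}\ud x\lesssim\lambda^{4-n}\quad\text{for }n>4 .
\end{equation}
From this and the defining property of $c_z$ we get
\begin{equation}\label{eq:czrule}
c_z\big(f'(B_z)(\chi\eta+h)\big)-\eta\in S^{a+1}\qquad\text{if }\eta\in S^a\text{ and }h\in S^{a,-1}.
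\end{equation}

\begin{lemma}\label{lem:inner}
Let $z$ be admissible, $F\in S^{a+2,4}$ and $c_z(F)\in S^{a+1/2}$. Then there is $h\in S^{a+1,1}\subset S^{a,0}$ with
\[
Ph+f'(B_z)h+F\in S^{a+1/2,2}.
\]
If in addition $|\partial_t^k\nabla^jF|\lesssim\lambda^2\rho^{-3-j}$ for all $j,k$, then $h\in\cB$.
\end{lemma}

\begin{proof}
Let $Y_n$ be the Banach space of continuous symmetric functions on $\bR^4$ which are $O((1+|y|)^{-n})$. The operator $(-\Delta)^{-1}$ maps $Y_3$ to $Y_1$ and $Y_5$ to $Y_2$, and $K:=(-\Delta)^{-1}f'(W)$ is compact on $Y_1$. The kernel of $1-K$ is contained in $\dot H^1$, so it equals $\ker H$. The range of $1-K$ therefore has codimension $2$, and it is the annihilator of $f'(W)\ker H$. For $Z\in\ker H$ and $\wt F\in Y_3$ we have $\la f'(W)Z,(-\Delta)^{-1}\wt F\ra=\la Z,\wt F\ra$. Hence $H$ has a bounded linear right inverse from $\{\wt F\in Y_3:\wt F\perp\ker H\}$ to $Y_1$.

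Define $\wt F$ by $\chi F-f'(W_z)c_z(F)=\lambda^{-2}\eee^{i\theta}\wt F(t,x/\lambda)$. Then $\wt F\perp\ker H$ and
\[
|\partial_t^k\nabla_y^j\wt F|\lesssim\lambda^{a-\delta}(1+|y|)^{-3-j}.
\]
Let $\wt h$ be its image under the right inverse, which commutes with $\partial_t$. Interior estimates give $|\partial_t^k\nabla_y^j\wt h|\lesssim\lambda^{a-\delta}(1+|y|)^{-1-j}$. So $h:=\chi\eee^{i\theta}\wt h(t,x/\lambda)\in S^{a+1,1}$.

For $|x|\le1$ we have $\Delta h+f'(B_z)h+F=f'(W_z)c_z(F)$, which satisfies the bounds of $S^{a+5/2,4}\subset S^{a+1/2,2}$. Where $d\ge1$, each of the three terms on the left satisfies the bounds of $S^{a+1,0}$. Finally, $Dh+f'(Q)h\in S^{a+1,1}$. This proves the first claim.

Under the additional assumption, \eqref{eq:czbound} gives $|\partial_t^kc_z(F)|\lesssim\lambda$. The bounds on $\wt F$ and $\wt h$ then hold with $\lambda$ in place of $\lambda^{a-\delta}$, so $h\in\cB$.
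\end{proof}

\subsection{The field generated by the bubbles}
The smooth function
\[
\vartheta(y):=2\log(8+|y|^2)+16|y|^{-2}\log\big(1+|y|^2/8\big)
\]
satisfies $\Delta\vartheta=W$. Hence $\Theta_z(x):=z\big(4\log\lambda+\vartheta(x/\lambda)\big)$ satisfies $\Delta\Theta_z=W_z$. It follows that
\begin{equation}\label{eq:R}
\begin{aligned}
R[z]&:=P(B_z-\chi D\Theta_z)+f(B_z)\\
&\phantom{:}=(\chi^3-\chi)f(W_z)-\chi D^2\Theta_z+\big([\Delta,\chi]+\chi f'(Q)\big)(W_z-D\Theta_z).
\end{aligned}
\end{equation}
For $|x|\gg\lambda$ we have $W_z\approx8z|x|^{-2}$ and $\Theta_z\approx4z\log|x|$. We therefore introduce
\[
R^0[z]:=-4\chi\log|x|\,D^2z+\big([\Delta,\chi]+\chi f'(Q)\big)\big(8|x|^{-2}z-4\log|x|\,Dz\big).
\]
This expression is real-linear in $(z,z',z'')$. Its coefficients are independent of $t$ and belong to $L^q$ for all $q<\infty$. Dividing by the polynomial $\partial_t+\kappa$, we find real-linear forms $\ell,\ell_0,\ell_1:\bC\to\bR$ such that
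\begin{equation}\label{eq:ellforms}
\la\psi^*,iR^0[z]\ra=\ell(z)+(\partial_t+\kappa)\big(\ell_0(z)+\ell_1(z')\big)
\end{equation}
for every function $z(t)$. We can now fix the constants:
\begin{equation}\label{eq:beta}
z_*:=\frac{\psi(0)}{4\kappa(\omega+i\kappa)}\neq0,\qquad\beta:=\ell(z_*)-1 .
\end{equation}
For a real function $p(t)$ we define
\begin{align*}
\Omega[z,p]&:=-\chi D\Theta_z-\cG R[z]+\big(p+\ell_0(z)+\ell_1(z')\big)\psi,\\
\cM z(t)&:=-(\cG R^0[z])(t,0)+\big(\ell_0(z)+\ell_1(z')\big)\psi(0).
\end{align*}
The operator $\cM$ is real-linear and commutes with time translations. The value $\cM z(t)$ depends only on the restriction of $z$ to $[t,\infty)$. By Lemma~\ref{lem:outer}(i), $\cM$ maps $S^a$ to $S^a$ for $a>0$.

\begin{lemma}\label{lem:field}
Let $z$ be admissible and let $p\in S^1$ be real. Then
\begin{gather}
P(B_z+\Omega[z,p])+f(B_z)-i\big(p'+\kappa p-\ell(z)\big)\psi\in S^{2,0},\label{eq:field1}\\
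\Omega[z,p]-\chi\big(-D\Theta_z+\cM z+p\,\psi(0)\big)\in S^{1,-1},\label{eq:field2}
\end{gather}
and $\Omega[z,p]\in S^{1,0}$. If $z$ and $p$ are changed by elements of $S^a$ with $a>1$, then these three expressions change by elements of $S^{a+1,0}$, $S^{a,-1}$ and $S^{a,0}$ respectively.
\end{lemma}

\begin{proof}
For $|x|\le2$ we have $|\nabla_z^l\nabla_x^j\Theta_z|\lesssim\lambda^{1-l}|\log\lambda|\rho^{-j}$. Hence $\chi D\Theta_z$ and $R[z]$ belong to $S^{1,0}$, and their increments belong to $S^{a,0}$. The function $\vartheta-4\log|y|$ is in $L^4(\bR^4)$, and so are its images under powers of $y\cdot\nabla$. Therefore
\[
\big\|\nabla_z^l(\Theta_z-4z\log|x|)\big\|_{L^4}\lesssim\lambda^{2-l}.
\]
We also have $|x|^4\big|\nabla_z^l(W_z-8z|x|^{-2})\big|\lesssim\lambda^{3-l}$ and $Q^2\lesssim d^4$. On the support of $\nabla\chi$ these bounds persist after differentiation in $x$. Thus $R[z]-R^0[z]\in S^2L^4$, and its increment is in $S^{a+1}L^4$.

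By \eqref{eq:PG}, \eqref{eq:R} and \eqref{eq:ellforms}, the expression in \eqref{eq:field1} equals $i\la\psi^*,i(R^0[z]-R[z])\ra\psi$. The expression in \eqref{eq:field2} equals
\[
-\big(\cG R[z]-\chi\cdot(\cG R[z])(t,0)\big)-\chi\cdot\cG\big(R[z]-R^0[z]\big)(t,0)+\big(p+\ell_0(z)+\ell_1(z')\big)\big(\psi-\chi\psi(0)\big).
\]
All the claims now follow from Lemma~\ref{lem:outer} and the embedding $W^{2,4}\subset L^\infty$.
\end{proof}

\subsection{The nonlocal equation for the scale and the phase}
Put $\sigma:=\kappa/2$ and $\mathfrak m(\tau):=(1+|\tau|)\log(2+|\tau|)$. For a function $F$ of $t\in\bR$, with values in $\bC$ or in $L^2(\bT^4)$, let $\wh F$ be the Fourier transform in time of $\eee^{\sigma t}F$, and let $\|F\|_{(s)}:=\|\mathfrak m^s\wh F\|_{L^2}$. Since $\mathfrak m$ is even, bounded real-linear operators on $L^2(\bT^4)$ are bounded for these norms.

\begin{lemma}\label{lem:mult}
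For $v\in C_c^\infty(\bR)$ we have $\|\cM v\|_{(0)}\lesssim\|v\|_{(1)}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} On the Fourier side, $D$ is the multiplication by $\zeta:=-\tau-\omega-i\sigma$. Let $\dirac$ be the difference of the Dirac masses at $0$ and $x_*$, and let
\[
K_\zeta:=(-\Delta-\zeta)^{-1}\dirac=\frac{2}{(2\pi)^4}\sum_{|k|^2\text{ odd}}\frac{\eee^{ik\cdot x}}{|k|^2-\zeta},\qquad K_\zeta^{\rm reg}:=K_\zeta-K_0-\zeta\Delta^{-2}\dirac .
\]
We claim that
\begin{equation}\label{eq:green}
\|QK_\zeta\|_{L^2}^2+|K_\zeta^{\rm reg}(0)|\lesssim\mathfrak m(\tau).
\end{equation}
We may assume that $|\zeta|\ge4$. In this step, sums run over odd positive integers. By Jacobi's theorem, the number of $k\in\bZ^4$ with $|k|^2=n$ is $r(n)=8\sum_{j|n}j$ for odd $n$. Hence, for $s\ge2$,
\begin{equation}\label{eq:count}
\sum_{n\le s}r(n)=8\sum_{l\le s}\sum_{j\le s/l}j=8\sum_{l\le s}\Big(\frac{s^2}{4l^2}+O\Big(\frac sl\Big)\Big)=\frac{\pi^2}4s^2+O(s\log s).
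\end{equation}
In particular $r(n)\lesssim n\log(2n)$. Up to constant factors, $\|K_\zeta-K_0\|_{L^2}^2$ and $K^{\rm reg}_\zeta(0)$ are equal to
\[
\sum_nr(n)\frac{|\zeta|^2}{n^2|n-\zeta|^2}\qquad\text{and}\qquad\sum_nr(n)\phi(n),\quad\text{where }\phi(s):=\frac{\zeta^2}{s^2(s-\zeta)} .
\]
By dyadic summation and \eqref{eq:count}, the terms with $n\notin I:=[|\zeta|/2,2|\zeta|]$ contribute $O(|\zeta|\log|\zeta|)$ to each sum. The terms with $n\in I$ contribute $O(|\zeta|\log|\zeta|)$ to the first sum, because $|\Im\zeta|=\sigma$. For the second sum, summation by parts and \eqref{eq:count} give
\[
\Big|\sum_{n\in I}r(n)\phi(n)\Big|\lesssim\int_I|\phi(s)|s\ud s+|\zeta|\log|\zeta|\Big(\sup_I|\phi|+\int_I|\phi'|\ud s\Big)\lesssim|\zeta|\log|\zeta| ,
\]
since $|\phi|\lesssim|s-\zeta|^{-1}$ and $|\phi'|\lesssim|s-\zeta|^{-2}$ on $I$. As $QK_0$ is bounded, \eqref{eq:green} follows.

\textbf{Step 2.} Let $h:=-\cG R^0[v]+(\ell_0(v)+\ell_1(v'))\psi$. Then $\cM v=h(\cdot,0)$ and, by \eqref{eq:PG} and \eqref{eq:ellforms},
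\[
Ph=-R^0[v]-i\ell(v)\psi .
\]
The function $G:=\chi(8|x|^{-2}v-4\log|x|\,Dv)$ satisfies $(D+\Delta)G=-32\pi^2v\dirac+R_1$, where $R_1:=R^0[v]-f'(Q)G$. Let $h_0$ be the solution of $(D+\Delta)h_0=-R_1$ which vanishes for large $t$. As in Lemma~\ref{lem:outer}(i), $h$, $h_0$ and their time derivatives grow at most linearly in $W^{2,4}$ as $t\to-\infty$.

The function $G_0:=G+h_0$ satisfies $\wh G_0=32\pi^2\wh vK_\zeta$. Near the origin, $32\pi^2K_0-8|x|^{-2}$ and $32\pi^2\Delta^{-2}\dirac+4\log|x|$ are smooth. Hence $\wh h_0(\tau,0)=\big(C'+C''\zeta+32\pi^2K_\zeta^{\rm reg}(0)\big)\wh v(\tau)$ for some constants $C',C''$. By \eqref{eq:green},
\begin{equation}\label{eq:h0}
\|h_0(\cdot,0)\|_{(0)}+\|QG_0\|_{(1/2)}\lesssim\|v\|_{(1)} .
\end{equation}

\textbf{Step 3.} The difference $h_1:=h-h_0$ solves $Ph_1=F_1:=-f'(Q)G_0-i\ell(v)\psi$. It vanishes for large $t$ and grows at most linearly as $t\to-\infty$, so
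\[
h_1(t)=\cG F_1(t)-\psi\int_0^\infty\eee^{-\kappa s}\la\psi^*,iF_1(t-s)\ra\ud s .
\]
Since $0<\sigma<\kappa$, \eqref{eq:group} and Minkowski's inequality give $\|h_1\|_{(1/2)}\lesssim\|F_1\|_{(1/2)}\lesssim\|v\|_{(1)}$. Now write the equation as
\[
(D+\Delta)h_1=-QF_2-i\ell(v)\psi,\qquad F_2:=Q\big(2(G_0+h_1)+\overline{G_0+h_1}\big).
\]
Then $\wh h_1(\tau,0)=\frac12\int K_\zeta\big(Q\wh F_2+i\wh{\ell(v)}\psi\big)\ud x$. The integral $\int K_\zeta\psi$ is bounded because $\psi$ is smooth. By \eqref{eq:green} and the Cauchy--Schwarz inequality,
\[
\|h_1(\cdot,0)\|_{(0)}\lesssim\|F_2\|_{(1/2)}+\|v\|_{(0)}\lesssim\|v\|_{(1)}.
\]
Together with \eqref{eq:h0}, this proves the lemma.
\end{proof}

For $\eta\in S^a$ with $a>1$ we set $p_\eta(t):=-\int_0^\infty\eee^{\kappa s}\ell(\eta(t+s))\ud s$. Then $p_\eta\in S^a$ and $p_\eta'+\kappa p_\eta=\ell(\eta)$.

\begin{lemma}\label{lem:reduced}
\begin{enumerate}[(i)]
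\item Let $\gamma:\bC\to\bC$ be real-affine. There exist an admissible $z$ and a real $p\in S^1$ such that $p'+\kappa p=\ell(z)$ and
\begin{equation}\label{eq:red1}
-4\log\lambda\,Dz+\cM z+p\,\psi(0)-z\gamma(z'/z)\in S^\infty .
\end{equation}
\item Let $z$ be admissible, $a\ge3/2$ and $r\in S^a$. Let $e_0(t),e_1(t)$ be real-linear maps of $\bC$, bounded with all their derivatives. There exists $\eta\in S^a$ such that
\begin{equation}\label{eq:red2}
-4\log\lambda\,D\eta+\cM\eta+p_\eta\psi(0)+e_0\eta+e_1\eta'+r\in S^\infty .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We first truncate the high time frequencies. Let $\epsilon_1>0$ be small and $T$ large, and set $\|v\|_k:=\sup_{t\ge T}\|v\|_{H^k(t,t+1)}$. Choose $\varphi\in C_c^\infty(-1,1)$ whose integer translates $\varphi_n:=\varphi(\cdot-n)$ sum to $1$, and $\wt\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $\mathsf P_n$ be the Fourier projection on $\{|\tau|\le\eee^{\epsilon_1n}\}$, and define
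\[
\cT v:=\sum_{n\ge T+2}\wt\varphi_n\mathsf P_n(\varphi_nv).
\]
If all derivatives of $v$ are bounded, then $\|(1-\mathsf P_n)(\varphi_nv)\|_{H^k}\lesssim\eee^{-j\epsilon_1n}$ for all $j,k$. Hence $v-\cT v\in S^\infty$ and $\cM(v-\cT v)\in S^\infty$. It is thus enough to make the expressions in \eqref{eq:red1} and \eqref{eq:red2} vanish on $[T,\infty)$ after replacing $\cM$ by $\cM\cT$.

Let $\varpi(t)=t^{\beta'}\eee^{-\kappa't}$ with $\kappa'\ge\kappa$. We claim that
\begin{align}
\big\|\varpi^{-1}\cM\cT(\varpi v)\big\|_k&\le C_k\|v\|_{k+2},\label{eq:T1}\\
\big\|\partial_t^k\big((t\varpi)^{-1}\cM\cT(\varpi v)\big)\big\|_0&\le C(\epsilon_1+T^{-1})\|\partial_t^kv\|_1+C_k\|v\|_k,\label{eq:T2}
\end{align}
where the last term is absent for $k=0$. The constants are independent of $\epsilon_1$ and $T$, they are locally uniform in $(\beta',\kappa')$, and $C$ is independent of $k$.

Indeed, the function $v_n:=\wt\varphi_n\mathsf P_n(\varphi_n\varpi v)$ satisfies
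\[
\|v_n\|_{(1)}\lesssim\eee^{\sigma n}\varpi(n)\min\big(\|v\|_2,\,(1+\epsilon_1n)\|v\|_1\big).
\]
Moreover, $\cM v_n$ vanishes for $t\ge n+2$. By Lemma~\ref{lem:mult},
\[
\|\cM\cT(\varpi v)\|_{L^2(t,t+1)}\lesssim\sum_{n\ge t-2}\eee^{-\sigma t}\|v_n\|_{(1)}\lesssim\varpi(t)\min\big(\|v\|_2,\,(1+\epsilon_1t)\|v\|_1\big),
\]
because $\kappa'>\sigma$. This is the case $k=0$, and it defines $\cM\cT(\varpi v)$ whenever $\|v\|_1<\infty$. For $k\ge1$ we use that $\partial_t$ commutes with $\cM$ and $\mathsf P_n$. The term in which all the derivatives fall on $v$ is covered by the case $k=0$. The other terms have the same form, with differentiated cut-offs and weights, and contain at most $k-1$ derivatives of $v$.

In both parts we will obtain an equation $v=\Phi(v)$, where $\Phi$ is a contraction for $\|\cdot\|_1$ and
\begin{equation}\label{eq:tame}
\|\partial_t^k\Phi(v)\|_1\le\tfrac12\|\partial_t^kv\|_1+C_k(\|v\|_k)\qquad\text{for all }k\ge1,
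\end{equation}
with nondecreasing functions $C_k$. By induction on $k$, the iterates $\Phi^j(0)$ are then bounded in every norm $\|\cdot\|_k$. Hence the fixed point is smooth, and all its derivatives are bounded.

\textbf{Step 2.} We prove (i). For $\|v\|_1\le1$ we put
\[
\mu(t):=1-\int_t^\infty s^{-3/2}\ell(v(s))\ud s,\qquad\xi:=\mu z_*+t^{-1/2}v,\qquad z:=\lambda_0\xi,\qquad p:=t\lambda_0\mu .
\]
Then $p'+\kappa p=\lambda_0\big((\beta+1)\mu+t\mu'\big)=\ell(z)$ by \eqref{eq:beta}. Also $\xi=z_*+t^{-1/2}\wt v$, where $\wt v$ is linear in $v$ and $\|\wt v-v\|_{k+1}\le C_k\|v\|_k$. In particular $|\xi-z_*|\le|z_*|/2$ if $T$ is large. Let $D_\kappa:=D-i\kappa$. We have
\[
Dz=\lambda_0\Big(D_\kappa\xi+\frac{i\beta}t\xi\Big),\qquad-\log\lambda=\kappa t-\beta\log t-\log|\xi|,\qquad D_\kappa(\mu z_*)+\frac{\mu\psi(0)}{4\kappa}=i\mu'z_* .
\]
After division by $4\kappa t\lambda_0$, the truncated equation therefore becomes
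\begin{equation}\label{eq:fixed}
D_\kappa(t^{-1/2}v)=-\frac{\cM\cT(\lambda_0z_*)+\cM\cT(t^{-1/2}\lambda_0\wt v)}{4\kappa t\lambda_0}-it^{-3/2}\ell(v)z_*+\frac{\log t}t\big(n_0(t,\xi)+n_1(t,\xi)\xi'\big).
\end{equation}
Here $n_0$ and the real-linear map $n_1$ are bounded with all their derivatives for $t\ge2$ and $|\xi-z_*|\le|z_*|/2$.

We invert $D_\kappa$ by $D_\kappa^{-1}r(t)=i\int_0^\infty\eee^{(i\omega-\kappa)s}r(t+s)\ud s$. The operator $t^{1/2}D_\kappa^{-1}t^{-1/2}$ is bounded from $\|\cdot\|_0$ to $\|\cdot\|_1$, and it commutes with $\partial_t^k$ up to terms of lower order. This turns \eqref{eq:fixed} into an equation $v=\Phi(v)$.

We apply \eqref{eq:T1} to the first nonlocal term, and \eqref{eq:T2} with $\varpi=t^{-1/2}\lambda_0$ to the second. For the local terms we use $H^1\subset L^\infty$. We find that on the unit ball of $\|\cdot\|_1$ both the size and the Lipschitz constant of $\Phi$ are at most $C(\epsilon_1+T^{-1/2}\log T)$. By the Leibniz rule,
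\[
\|\partial_t^k(n_0+n_1\xi')\|_0\le C\|\partial_t^k\xi\|_1+C_k(\|\xi\|_k),
\]
where for $k=1$ we use $\||\xi'|^2\|_0\lesssim\|\xi'\|_0\|\xi'\|_1$. Hence \eqref{eq:tame} holds if $\epsilon_1$ is small and $T$ is large, independently of $k$. The fixed point gives an admissible $z$ and $p\in S^1$.

\textbf{Step 3.} For (ii), we write the truncated equation as
\[
\eta=D^{-1}\Big[\frac{\cM\cT\eta+p_\eta\psi(0)+e_0\eta+e_1\eta'+r}{4\log\lambda}\Big],\qquad D^{-1}F(t):=i\int_0^\infty\eee^{i\omega s}F(t+s)\ud s .
\]
Let $0<\delta\le\frac14$, $\varpi=\eee^{-(a-\delta)\kappa t}$ and $\eta=\varpi v$. The function $t/\log\lambda$ is bounded with all its derivatives, and $\|\varpi^{-1}p_\eta\|_k\lesssim\|v\|_k$ because $a-\delta\ge\frac54$. By \eqref{eq:T2}, we obtain an affine equation $v=\Phi(v)$, in which $\Phi$ has Lipschitz constant $O(\epsilon_1+T^{-1})$ and satisfies \eqref{eq:tame}. We can choose $\epsilon_1$ and $T$ independently of $\delta$. The iterates, written in terms of $\eta$, then do not depend on $\delta$. Hence their limit belongs to $S^a$.
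\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}
\textbf{Step 1.} We construct a first approximation with $\Psi(U)\in S^{3/2,2}$. With $y=x/\lambda$ we have $D\Theta_z=4\log\lambda\,Dz+\Xi$, where
\[
\Xi:=z\Big(\big(iz'/z-\omega\big)\vartheta(y)+i\Re(z'/z)\big(4-y\cdot\nabla\vartheta(y)\big)\Big).
\]
Since $\vartheta$ grows logarithmically, $\chi\Xi\in\cB$ for admissible $z$. Apply formula \eqref{eq:cz}, without the cut-off, to $f'(W_z)\Xi$. By a change of variables, the result has the form $z\gamma(z'/z)$, where $\gamma$ is a fixed real-affine map.

Let $z,p$ be given by Lemma~\ref{lem:reduced}(i) for this $\gamma$, and let $\Omega:=\Omega[z,p]$. By \eqref{eq:field2} and \eqref{eq:red1},
\[
\Omega-\chi\big(z\gamma(z'/z)-\Xi\big)\in S^{1,-1}.
\]
Thus $\Omega\in S^{1,0}\cap\cB$. The function $F:=f'(B_z)\Omega$ belongs to $S^{3,4}$ and satisfies the additional assumption of Lemma~\ref{lem:inner}.

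By the choice of $\gamma$, the function $f'(W_z)(z\gamma(z'/z)-\Xi)$ is orthogonal on $\bR^4$ to $(\Lambda W)_z$ and $(iW)_z$. The cut-offs alter it only for $|x|\ge1$, which contributes to $c_z(F)$ an element of $S^3$. By \eqref{eq:czrule}, $c_z(F)\in S^2$. Let $h$ be given by Lemma~\ref{lem:inner} with $a=1$, and set $w:=\Omega+h\in S^{1,0}\cap\cB$. Then \eqref{eq:expand} and \eqref{eq:field1} give $\Psi(Q+B_z+w)\in S^{3/2,2}$.

\textbf{Step 2.} Suppose that $z$ is admissible, $w\in S^{1,0}\cap\cB$ and $F:=\Psi(Q+B_z+w)\in S^{a,2}$, with $a\ge3/2$. We find $\eta\in S^a$ and $h\in S^{a,0}$ such that $\wt U:=Q+B_{z+\eta}+w+h$ satisfies $\Psi(\wt U)\in S^{a+1/2,2}$. Note that $z+\eta$ is then admissible and $w+h\in S^{1,0}\cap\cB$, so this step can be repeated.

Write $B=B_z$ and $\wt B=B_{z+\eta}$. For any $\eta$ and $h$ in these classes, the term $\cR$ in \eqref{eq:expand} changes by an element of $S^{a+1,2}$. Moreover $(f'(\wt B)-f'(B))h\in S^{2a+1,4}\subset S^{a+1/2,2}$. Hence, modulo $S^{a+1/2,2}$,
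\begin{equation}\label{eq:step}
\Psi(\wt U)\equiv\big[F+P(\wt B-B+h)+f(\wt B)-f(B)\big]+f'(B)h+\big(f'(\wt B)-f'(B)\big)w .
\end{equation}
By Lemma~\ref{lem:outer}(ii) there is $h_F\in S^{a,0}$ with $Ph_F=-F$. Set
\[
h_{\rm out}:=h_F+\Omega[z+\eta,p_\eta]-\Omega[z,0]\in S^{a,0},\qquad G:=f'(B)h_{\rm out}+\big(f'(\wt B)-f'(B)\big)w\in S^{a+2,4}.
\]
By Lemma~\ref{lem:field}, the bracket in \eqref{eq:step} belongs to $S^{a+1,0}$ when $h=h_{\rm out}$. If $c_z(G)\in S^{a+1/2}$, then Lemma~\ref{lem:inner} applied to $G$ gives a function $h_{\rm in}$, and $h:=h_{\rm out}+h_{\rm in}$ has the required property. It remains to choose $\eta$ so that $c_z(G)\in S^{a+1/2}$.

By Taylor's formula, modulo $S^{2a-1,0}$ and $S^{2a+1,4}$ respectively,
\[
\chi(\Theta_{z+\eta}-\Theta_z)\equiv\chi\big(4\eta\log\lambda+\Xi_1\eta\big),\qquad\big(f'(\wt B)-f'(B)\big)w\equiv\Xi_2\eta .
\]
Here $\Xi_1\eta=\eta\vartheta(y)+z\Re(\eta/z)(4-y\cdot\nabla\vartheta(y))$, and $\Xi_2\eta$ is the derivative of $f'(B_z)$ in the direction $\eta$, applied to $w$. We have $|\partial_t^k\Xi_1|\lesssim\rho/\lambda$. Since $w\in\cB$, it follows that
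\[
|\partial_t^k(f'(B)\Xi_1)|+|\partial_t^k(f'(B)\partial_t\Xi_1)|+|\partial_t^k\Xi_2|\lesssim\lambda\rho^{-3}.
\]
By \eqref{eq:czbound}, the terms containing $\Xi_1$ and $\Xi_2$ contribute to $c_z(G)$ an expression $e_0\eta+e_1\eta'$. Its coefficients do not depend on $\eta$ and are bounded with all their derivatives. We include in it the term $-4i(\lambda'/\lambda)\eta$ produced by $-D(4\eta\log\lambda)$. Using Lemma~\ref{lem:field}, \eqref{eq:czrule} and $2a-1\ge a+\frac12$, we obtain
\[
c_z(G)\equiv-4\log\lambda\,D\eta+\cM\eta+p_\eta\psi(0)+e_0\eta+e_1\eta'+c_z\big(f'(B)h_F\big)\quad\text{modulo }S^{a+1/2}.
\]
The last term is in $S^a$ and does not depend on $\eta$. Lemma~\ref{lem:reduced}(ii) provides the required $\eta$.

\textbf{Step 3.} Starting from Step 1 and iterating Step 2, we obtain corrections $\eta_j\in S^{j/2}$ and $h_j\in S^{j/2,0}$ for $j\ge3$. We sum them by Borel's procedure. Multiply $\eta_j$ and $h_j$ by $\phi(t-t_j)$, where $\phi$ is smooth, $\phi=0$ on $(-\infty,0]$ and $\phi=1$ on $[1,\infty)$. Choose $t_j\to\infty$ so fast that, for derivatives of order at most $j$, the products satisfy the defining bounds with $\delta=\frac14$ and with the constant $2^{-j}$.

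Adding all these products to the first approximation gives an admissible $z$ and $w\in S^{1,0}\cap\cB$. For each $j$, they differ by elements of $S^{j/2}$ and $S^{j/2,0}$ from an approximation whose error is in $S^{j/2,2}$. Hence $\Psi(U)\in S^{j/2,4}$ for every $j$, which proves the proposition.\qed

\section{Modulation Analysis}\label{sec:mod}
From now on $z=\lambda\eee^{i\theta}$ and $U$ are those of Proposition~\ref{prop:approx}, and $t$ is large. We write $o(1)$ for quantities tending to $0$ as $t\to\infty$, uniformly in all the functions involved. By \eqref{eq:cubic}, $u=\eee^{i\omega t}(U+g)$ solves \eqref{eq:nls} if and only if
\begin{equation}\label{eq:g}
i\partial_tg=\cH g+F,\qquad\cH:=-\Delta+\omega-f'(U),\qquad F:=-\Psi(U)-f'(g)U-f(g).
\end{equation}
We only consider smooth symmetric solutions $g$.

Write $\cH=H_z+V$, where $H_z:=-\Delta-f'(B_z)$. We have $U-B_z\in\cB$ and $|B_z|+|\partial_tB_z|+\rho|\nabla B_z|\lesssim\rho^{-1}$. Hence the real-linear multiplication operator $V$ satisfies
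\begin{equation}\label{eq:V}
|V|+|\partial_tV|+\rho|\nabla V|\lesssim1 .
\end{equation}

\subsection{Bounds on the modulation parameters}
\subsubsection{Basic modulation}
Let $Z_1:=\chi(\Lambda W)_z$, $Z_2:=\chi(iW)_z$ and
\[
m:=\la iZ_2,Z_1\ra=128\pi^2\lambda^2|\log\lambda|+O(\lambda^2).
\]
We have $|Z_j|+|\partial_tZ_j|+\rho|\nabla Z_j|\lesssim\lambda\rho^{-2}$, and $H_zZ_j$ is supported in $\{1\le d\le2\}$. Therefore $|m'|\lesssim m$ and
\begin{equation}\label{eq:Z}
\begin{gathered}
\|Z_j\|_{L^2}+\|\partial_tZ_j\|_{L^2}+\|\rho\nabla Z_j\|_{L^2}\lesssim\sqrt m,\\
\|\rho Z_j\|_{L^2}+\|Z_j\|_{L^{4/3}}+\|H_zZ_j\|_{L^2}\lesssim\lambda=o(\sqrt m).
\end{gathered}
\end{equation}
Every symmetric $g\in H^1$ has a unique decomposition satisfying the localized orthogonality conditions
\begin{equation}\label{eq:orth}
g=c_1Z_1+c_2Z_2+h,\qquad c=(c_1,c_2)\in\bR^2,\qquad\int_{|x|\le2}\chi(x/\lambda)h\ud x=0,
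\end{equation}
and $|c|\lesssim\|g\|_{L^4}$. We measure $g$ in the time-dependent norm
\[
\|g\|_*^2:=\|h\|_{H^1}^2+m|c|^2 .
\]
From \eqref{eq:Z} we get
\begin{gather}
\lambda\|g\|_{H^1}+\|g\|_{L^2}+\|\rho\nabla g\|_{L^2}\lesssim\|g\|_*\lesssim\|g\|_{H^1},\label{eq:norms}\\
\la H_zg,g\ra=\la H_zh,h\ra+o(1)\|g\|_*^2=O(\|g\|_*^2).\label{eq:Hgg}
\end{gather}

\subsubsection{Refined modulation}
Differentiating \eqref{eq:orth} would produce in $c'$ a term of size $\lambda^{-2}\|h\|_{H^1}$, which is far too large. We work instead with the modified parameters
\[
\wt c_1:=c_1+\frac{\la iZ_2,h\ra}m=\frac{\la iZ_2,g\ra}m,\qquad\wt c_2:=c_2-\frac{\la iZ_1,h\ra}m=-\frac{\la iZ_1,g\ra}m .
\]

\begin{lemma}\label{lem:mod}
We have $\sqrt m\,|\wt c-c|=o(1)\|g\|_*$. If $g$ solves \eqref{eq:g}, then
\[
\sqrt m\,|\wt c\,'|\lesssim\|g\|_{L^2}+\|F\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $|\la iZ_j,h\ra|\lesssim\|Z_j\|_{L^{4/3}}\|h\|_{L^4}\lesssim\lambda\|h\|_{H^1}$. For the second, we compute
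\[
\ddt\la iZ_j,g\ra=\la i\partial_tZ_j-H_zZ_j-VZ_j,g\ra-\la Z_j,F\ra ,
\]
and use \eqref{eq:V}, \eqref{eq:Z} and $|m'|\lesssim m$.
\end{proof}

\subsection{Control of the stable and unstable components}
Let $Y^\pm:=\lambda^{-2}\chi\alpha^\pm_z$ and $a^\pm:=\la Y^\pm,g\ra$. The functions $\alpha^\pm$ are in the Schwartz class, so \eqref{eq:alpha} gives $\la Y^\pm,Z_j\ra=O(\lambda)$. Also $\|Y^\pm\|_{L^{4/3}}\lesssim1$. Hence
\begin{equation}\label{eq:a}
a^\pm=\la Y^\pm,h\ra+o(1)\|g\|_*=O(\|g\|_*).
\end{equation}

\begin{lemma}\label{lem:a}
If $g$ solves \eqref{eq:g}, then
\[
\pm\ddt(a^\pm)^2\ge\frac\nu{\lambda^2}(a^\pm)^2-C\big(\|g\|_{L^2}^2+\|F\|_{L^2}^2\big).
\]
\end{lemma}

\begin{proof}
We have $\ddt a^\pm=\la\partial_tY^\pm+\cH(iY^\pm),g\ra+\la iY^\pm,F\ra$. By \eqref{eq:alpha}, $H_z(iY^\pm)=\pm\nu\lambda^{-2}Y^\pm+O_{L^2}(1)$. Moreover $\|Y^\pm\|_{L^2}+\|\partial_tY^\pm\|_{L^2}\lesssim\lambda^{-1}$. Using \eqref{eq:V} we obtain
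\[
\Big|\ddt a^\pm\mp\frac\nu{\lambda^2}a^\pm\Big|\lesssim\frac1\lambda\big(\|g\|_{L^2}+\|F\|_{L^2}\big).
\]
Now multiply by $2|a^\pm|$ and apply Young's inequality.
\end{proof}

\section{Bootstrap Argument}\label{sec:boot}
\subsection{A virial-type correction}
Let $X$ be the vector field on $\bT^4$ which equals $\chi(x)x$ near $0$, is invariant under translation by $x_*$, and vanishes for $d\ge2$. Let $\varrho$ be the smooth function equal to $\chi|x|^2+1-\chi$ near $0$, invariant under the same translation, and equal to $1$ for $d\ge2$. Then $\varrho\simeq d^2$ and $|\nabla\varrho|\lesssim d$. We introduce the antisymmetric operator
\[
\cD g:=\frac{\lambda'}\lambda\Big(X\cdot\nabla g+\frac12(\operatorname{div}X)g\Big)-i\theta'g
\]
and the functionals
\[
\cI:=\la(\cH+i\cD)g,g\ra,\qquad\cJ:=\la\varrho g,g\ra,\qquad\cN:=\cI+K\big(m|\wt c|^2+\cJ+(a^+)^2\big).
\]

\begin{proposition}\label{prop:energy}
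If the constant $K$ is large enough, then for all large $t$
\begin{equation}\label{eq:N1}
|\cN|\lesssim\|g\|_*^2\lesssim\cN+K(a^-)^2 .
\end{equation}
If $g$ solves \eqref{eq:g}, then
\begin{equation}\label{eq:N2}
\ddt\cN\ge-C\big(\|g\|_*^2+\lambda^{-2}\|F\|_{H^1}^2\big).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $E^2:=m|\wt c|^2+\cJ+(a^+)^2+(a^-)^2$. Then $E\lesssim\|g\|_*$. By \eqref{eq:V}, \eqref{eq:norms} and \eqref{eq:Hgg},
\begin{equation}\label{eq:I}
\cI=\la H_zh,h\ra+o(1)\|g\|_*^2+O(\|g\|_{L^2}\|g\|_*).
\end{equation}
This gives the first inequality in \eqref{eq:N1}.

Choose smooth functions $\chi_1,\chi_2$ of $d$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $d\le\frac12$ and $\chi_1=0$ for $d\ge1$. Then
\[
\la H_zh,h\ra=\sum_{j=1,2}\la H_z(\chi_jh),\chi_jh\ra+O(\|h\|_{L^2}^2).
\]
By \eqref{eq:orth}, we can apply \eqref{eq:coer} to $\chi_1h$ after rescaling and a change of phase. On the support of $\chi_2$ the potential is $O(\lambda^2)$. With \eqref{eq:a}, we obtain for some $c_0>0$
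\begin{equation}\label{eq:Hhh}
\la H_zh,h\ra\ge c_0\|h\|_{H^1}^2-C\big(E^2+\|h\|_{L^2}^2\big)-o(1)\|g\|_*^2 .
\end{equation}
Lemma~\ref{lem:mod} gives $\sqrt m|c|\le E+o(1)\|g\|_*$. By Hardy's inequality and \eqref{eq:Z},
\[
\|h\|_{L^2}^2\le\|d^{-1}h\|_{L^2}\|d\,h\|_{L^2}\lesssim\|h\|_{H^1}\big(\cJ^{1/2}+\lambda|c|\big).
\]
Hence $m|c|^2+\|h\|_{L^2}^2+\|g\|_{L^2}^2\lesssim E\|g\|_*+o(1)\|g\|_*^2$. We insert this in \eqref{eq:I} and \eqref{eq:Hhh} and use Young's inequality. The result is $\cI\ge\frac{c_0}2\|g\|_*^2-CE^2$, which proves \eqref{eq:N1}.

\textbf{Step 2.} The operator $\cH+i\cD$ is symmetric, and $\partial_tg=-i(\cH+i\cD)g-\cD g-iF$. Therefore
\[
\ddt\cI=\big\la\big(\partial_t\cH+[\cD,\cH]+i\partial_t\cD\big)g,g\big\ra-2\la(\cH+i\cD)g,iF\ra .
\]
In the region $|x|\le1$ we have $\cD=\frac{\lambda'}\lambda(x\cdot\nabla+2)-i\theta'$ and $B_z=W_z$, so that
\[
[\cD,\Delta]=-2\frac{\lambda'}\lambda\Delta,\qquad\partial_t\big(f'(B_z)\big)+[\cD,f'(B_z)]=-2\frac{\lambda'}\lambda f'(B_z).
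\]
Thus $\partial_tH_z+[\cD,H_z]+2\frac{\lambda'}\lambda H_z$ is a second order operator whose coefficients are bounded in $C^1$ and supported in $\{d\ge1\}$. By \eqref{eq:norms} and \eqref{eq:Hgg},
\[
\big|\big\la(\partial_tH_z+[\cD,H_z])g,g\big\ra\big|\lesssim|\la H_zg,g\ra|+\|\rho\nabla g\|_{L^2}^2+\|g\|_{L^2}^2\lesssim\|g\|_*^2 .
\]
By \eqref{eq:V}, $\partial_tV+[\cD,V]$ is a bounded multiplication operator. Next, $\|(\partial_t\cD)g\|_{L^2}\lesssim\|g\|_*$. Since $U$ is bounded in $L^4$, the term containing $F$ is $O(\|g\|_{H^1}\|F\|_{H^1})$. We conclude that $|\cI'|\lesssim\|g\|_*^2+\lambda^{-2}\|F\|_{H^1}^2$.

An integration by parts gives
\[
\ddt\cJ=-2\la g\nabla\varrho,i\nabla g\ra+2\la\varrho g,if'(U)g\ra-2\la\varrho g,iF\ra=O\big(\|g\|_*^2+\|F\|_{L^2}^2\big),
\]
because $\varrho|U|^2\lesssim1$. The two remaining terms of $\cN$ are covered by Lemmas~\ref{lem:mod} and~\ref{lem:a}.
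\end{proof}

\subsection{Higher Sobolev norms}
Below, $A_s$ denotes constants which depend only on $s$ and $U$. We have $\|U\|_{C^s}+\|\partial_tU\|_{C^s}\lesssim\eee^{A_st}$. By Proposition~\ref{prop:approx}, the product rule in $H^s\cap L^\infty$ and the embedding $H^3\subset L^\infty$,
\begin{equation}\label{eq:F}
\|F\|_{H^s}\le C_{s,M'}\eee^{-M't}+C_s\eee^{A_st}\|g\|_{H^3}\|g\|_{H^s}\qquad\text{if }\|g\|_{H^3}\le1,
\end{equation}
for all integers $s\ge1$ and all $M'$.

\begin{lemma}\label{lem:high}
If $s\ge2$ is an integer and $g$ solves \eqref{eq:g} on $[t,T]$, then
\[
\|g(t)\|_{H^s}\lesssim_s\eee^{A_sT}\|g(T)\|_{H^s}+\eee^{A_st}\|g(t)\|_{H^{s-1}}+\int_t^T\eee^{A_s\tau}\big(\|g\|_{H^{s-1}}+\|F\|_{H^s}\big)\ud\tau .
\]
\end{lemma}

\begin{proof}
The equation reads $(i\partial_t+\Delta+V_0)g+U^2\bar g=F$, with the real potential $V_0:=2|U|^2-\omega$. We remove the term $U^2\bar g$ by setting $\wt g:=g+\frac12\Delta^{-1}(U^2\bar g)$. Using $i\partial_t\bar g=(\Delta+V_0)\bar g+\bar U^2g-\bar F$, we find
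\[
(i\partial_t+\Delta+V_0)\wt g=F+\tfrac12V_0\Delta^{-1}(U^2\bar g)+\tfrac12\Delta^{-1}\Big(i\partial_t(U^2)\bar g+[U^2,\Delta]\bar g+U^2\big(V_0\bar g+\bar U^2g-\bar F\big)\Big).
\]
The right-hand side is $O\big(\eee^{A_st}(\|g\|_{H^{s-1}}+\|F\|_{H^s})\big)$ in $H^s$. Also $\|\wt g-g\|_{H^s}\lesssim\eee^{A_st}\|g\|_{H^{s-1}}$. Since $V_0$ is real, it enters the $H^s$ energy identity for $\wt g$ only through commutators of order $s-1$. After increasing $A_s$, we get
\[
\Big|\ddt\|\wt g\|_{H^s}\Big|\lesssim\eee^{A_st}\big(\|g\|_{H^{s-1}}+\|F\|_{H^s}\big),
\]
and the lemma follows by integration.
\end{proof}

\subsection{Closing the bootstrap}
For $T>T_0$ and $b\in[-1,1]$, let $g$ be the solution of \eqref{eq:g} with the final data
\begin{equation}\label{eq:data}
g(T)=b\,\eee^{-MT}\frac{Y^-(T)}{\la Y^-(T),Y^-(T)\ra}.
\end{equation}
Then
\begin{equation}\label{eq:datasize}
a^-(T)=b\,\eee^{-MT},\qquad\|g(T)\|_{H^s}\lesssim_s\lambda(T)^{1-s}|a^-(T)|\quad\text{for }s\ge1 .
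\end{equation}
Since $H^3(\bT^4)$ is an algebra, this solution exists, is smooth and depends continuously on $b$ as long as its $H^3$ norm stays bounded.

\begin{proposition}\label{prop:boot}
There exist $K_0$, $M$ and $T_0$, where $T_0$ can be taken arbitrarily large, with the following property. Let $T_0\le T_1\le T$, and suppose that the solution with data \eqref{eq:data} satisfies on $[T_1,T]$
\begin{equation}\label{eq:boot}
|a^-(t)|\le\eee^{-Mt},\qquad\|g(t)\|_*\le K_0\eee^{-Mt},\qquad\|g(t)\|_{H^3}\le\eee^{-Mt/2}.
\end{equation}
Then the last two bounds hold with an extra factor $\frac12$. Moreover, for all $s$ and $M'$,
\begin{equation}\label{eq:all}
\|g(t)\|_{H^s}\le C_{s,M'}\eee^{-M't}\qquad\text{on }[T_1,T],
\end{equation}
with constants independent of $T$, $T_1$ and $b$.
\end{proposition}

\begin{proof}
We choose $K_0$, then $M$, then $T_0$. Constants denoted by $C$ or $A$ depend only on $U$. If $M$ and $T_0$ are large, \eqref{eq:F}, \eqref{eq:norms} and \eqref{eq:boot} give, for every $M'$,
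\begin{equation}\label{eq:F1}
\lambda^{-1}\|F\|_{H^1}\le C_{M'}\eee^{-M't}+\|g\|_* .
\end{equation}

\textbf{Step 1.} Take $M'=M+1$. For large $T_0$, the right-hand side of \eqref{eq:F1} is at most $(K_0+1)\eee^{-Mt}$. By \eqref{eq:N1} and \eqref{eq:datasize}, $\cN(T)\le Ca^-(T)^2$. Integrating \eqref{eq:N2} over $[t,T]$ and using \eqref{eq:N1}, we obtain
\[
\|g(t)\|_*^2\le C\Big(1+\frac{(K_0+1)^2}M\Big)\eee^{-2Mt}\le\frac{K_0^2}4\eee^{-2Mt},
\]
provided that $K_0^2\ge8C$ and $M\ge(K_0+1)^2$.

By \eqref{eq:norms}, $\|g\|_{H^1}\lesssim\lambda^{-1}\eee^{-Mt}$. We apply Lemma~\ref{lem:high} and \eqref{eq:F} with $s=2$ and then with $s=3$. The coefficient of $\|g\|_{H^s}$ under the integral is $O(\eee^{(A-M/2)\tau})$, which is integrable for large $M$. Gronwall's lemma gives $\|g(t)\|_{H^3}\le C_M\eee^{(A-M)t}$. This is at most $\frac12\eee^{-Mt/2}$ if $M$ and $T_0$ are large.

\textbf{Step 2.} Let $M'\ge M$. Choose $T'\ge T_0$, depending only on $M'$ and $T_0$, such that $\nu\lambda^{-2}\ge4M'$ for $t\ge T'$. For $t\le T'$, \eqref{eq:boot} gives $\|g\|_*\le C_{M'}\eee^{-M't}$.

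Suppose that $T>T'$. Let $t_1:=\max(T',T_1)$ and $\mathsf N:=\sup_{[t_1,T]}\eee^{M't}\|g(t)\|_*<\infty$. By Lemma~\ref{lem:a} and \eqref{eq:F1}, the function $q:=\eee^{2M't}(a^-)^2$ satisfies $q'\le-2M'q+C\mathsf N^2+C_{M'}$ on $[t_1,T]$. Integrating forward in time,
\[
\sup_{[t_1,T]}q\le q(t_1)+C_{M'}+C\mathsf N^2/M' .
\]
This also bounds $\eee^{2M'T}\cN(T)$, up to a factor $C$. Integrating \eqref{eq:N2} backward as in Step 1, we find $\mathsf N^2\le Cq(t_1)+C_{M'}+C\mathsf N^2/M'$. If $M\ge2C$, the last term can be absorbed. When $T_1=T_0$ we have $t_1=T'$ and $q(t_1)\le C_{M'}$, so that
\[
\|g(t)\|_*\le C_{M'}\eee^{-M't}\qquad\text{on }[T_0,T]\text{, for every }M'.
\]
By \eqref{eq:norms}, this is \eqref{eq:all} for $s=1$. By \eqref{eq:a} and \eqref{eq:datasize}, it also gives \eqref{eq:all} at $t=T$ for all $s$.

We conclude by induction on $s$, using Lemma~\ref{lem:high}, \eqref{eq:F} and Gronwall's lemma. The coefficient $\eee^{2A_s\tau}\|g\|_{H^3}$ has a uniformly bounded integral: for $s=2,3$ by the choice of $M$, and for $s\ge4$ by the case $s=3$ of \eqref{eq:all}.
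\end{proof}

\noindent\emph{Scope of \eqref{eq:all}.} As the proof shows, the bound \eqref{eq:all} requires \eqref{eq:boot} on the whole interval $[T_0,T]$. It is asserted, and used below, only in the case $T_1=T_0$. The improvement of \eqref{eq:boot} holds for every $T_1$.

\subsection{Choice of the final data by a topological argument}
\begin{proposition}\label{prop:shoot}
If $T_0$ is large enough, then for every $T>T_0$ there is $b\in[-1,1]$ such that the solution with data \eqref{eq:data} exists and satisfies \eqref{eq:boot} on $[T_0,T]$.
\end{proposition}

\begin{proof}
By \eqref{eq:datasize}, the bounds \eqref{eq:boot} hold at $t=T$ if $K_0$, $M$ and $T_0$ were chosen large. Let $[T_1(b),T]$ be the largest subinterval of $[T_0,T]$ ending at $T$ on which the solution exists and satisfies \eqref{eq:boot}. Suppose that $T_1(b)>T_0$ for all $b$. By Proposition~\ref{prop:boot}, the last two bounds in \eqref{eq:boot} are strict on this interval. Hence $\eee^{Mt}a^-(t)=\pm1$ at $t=T_1(b)$.

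At any time $t\in[T_1(b),T]$ at which $\eee^{Mt}|a^-(t)|=1$, Lemma~\ref{lem:a} and \eqref{eq:F1} give
\[
\ddt\big(\eee^{2Mt}(a^-)^2\big)\le2M-\nu\lambda^{-2}+C(K_0+1)^2<0,
\]
if $T_0$ is large. So the first bound fails immediately before such a time, which must therefore be $T_1(b)$. Since the crossing is transversal, $T_1$ is a continuous function of $b$, and $T_1(\pm1)=T$. Thus $b\mapsto\eee^{MT_1(b)}a^-(T_1(b))$ is a continuous map from $[-1,1]$ to $\{-1,1\}$ which takes both values. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g_n$ be the solutions given by Proposition~\ref{prop:shoot} for a sequence of final times tending to infinity. They satisfy \eqref{eq:all} with $T_1=T_0$, uniformly in $n$. By \eqref{eq:g}, $\partial_tg_n$ is bounded in every $H^s$ on compact time intervals. A subsequence therefore converges in $C_{\rm loc}([T_0,\infty);H^s)$, for all $s$, to a solution $g$ of \eqref{eq:g} with $\|g(t)\|_{H^s}\le C_{s,M'}\eee^{-M't}$ for all $s$ and $M'$. Then
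\[
u:=\eee^{i\omega t}(Q+B_z+w+g)
\]
is a smooth solution of \eqref{eq:nls} on $[T_0,\infty)\times\bT^4$.

Since $w\in S^{1,0}$ and $\|\rho^{-1}\|_{L^2}\lesssim1$, we have $\|w\|_{H^s}\lesssim\lambda^{3/2-s}$ for integers $s\ge1$, and by interpolation for all real $s\ge1$. Moreover $\|B_z-B_{z_*\lambda_0}\|_{H^1}\lesssim|z/\lambda_0-z_*|\to0$. This proves \eqref{eq:main1}.

By scaling, $\|B_z\|_{H^k}\simeq\lambda^{1-k}$ for integers $k\ge1$. For real $s\ge1$, interpolation gives $\|B_z\|_{H^s}\lesssim\lambda^{1-s}$. The reverse inequality follows by interpolating $H^k$ between $H^s$ and $H^{k+1}$, for an integer $k>s$. Hence $u$ is bounded in $H^1$, and for $s>1$ we have $\|u(t)\|_{H^s}\simeq\lambda_0(t)^{1-s}$ when $t$ is large. On bounded time intervals this also holds, because $u$ is smooth and has nonzero mass. This proves \eqref{eq:main2}.
\end{proof}

\appendix
\section{Heuristic computation of the concentration rate}\label{sec:heur}
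This formal computation explains \eqref{eq:beta}. It is not used in the proofs.

The mass of $\chi W_z$ is approximately $128\pi^2|\log\lambda||z|^2$. Its interaction energy with a smooth background $v$ is approximately $-\la f(W_z),v\ra\approx-32\pi^2\Re(\bar z\,v(t,0))$. In the frame rotating with frequency $\omega$, and with the logarithm treated as a constant, Hamilton's equation for $z$ is
\[
4|\log\lambda|\,(iz'-\omega z)=-v(t,0).
\]
Take $v=Q+p(t)\psi$, so that $v(t,0)=p\,\psi(0)$. If $z$ decays like $\eee^{-\kappa t}$ up to powers of $t$, then $|\log\lambda|\approx\kappa t$ and $z'\approx-\kappa z$. Hence $z\approx z_*p/t$.

In turn, the bubble acts on the background as a point source of strength $32\pi^2z$. Projecting on the stable mode gives $p'+\kappa p=\ell(z)\approx\ell(z_*)p/t$. Thus $p\approx t^{\ell(z_*)}\eee^{-\kappa t}$, and $z\approx z_*t^\beta\eee^{-\kappa t}$ with $\beta=\ell(z_*)-1$.

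\end{document}
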